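\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\def\F{\mathbb{F}}
\def\E{\mathbb{E}}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}

\title{A Note on the Ramsey Number of $3$-uniform Cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
How large can a set be, if its triples are colored red and blue
with no monochromatic clique of order $t$?
A random coloring allows $2^{(1/6+o(1))t^2}$ points.
Erd\H{o}s, Hajnal and Rado (1965) conjectured that far more is possible,
yet the exponent given by the random coloring has remained the record.
In this note, we show that it is not optimal, by coloring the triples of $2^{0.18t^2}$ points.
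The construction combines tensor products with blow-ups,
as does one of Even-Zohar and Linial from the study of graph inducibility.
\end{abstract}

\section{Introduction}\label{introsect}

Let the triples of a finite set be colored red and blue.
A \emph{red $K_t$} is a set of $t$ points all of whose triples are red,
and a \emph{blue $K_t$} is defined likewise.
The \emph{Ramsey number} $r_3(s,t)$ is the least $N$ such that
every such coloring on $N$ points has a red $K_s$ or a blue $K_t$.
We abbreviate $r_3(t) = r_3(t,t)$,
and write $r_k$ when $k$-sets are colored instead of triples.

The growth of $r_3(t)$ is one of the central problems of Ramsey theory.
Lower bounds for triples propagate to all higher uniformities
through the stepping-up lemma of Erd\H{o}s and Hajnal,
and the gap between the bounds for triples propagates with them.
See~\cite{grs,cfs,ms} for background.
Let us recall where things stand.

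Erd\H{o}s and Rado~\cite{er} proved that $r_3(t) \leq 2^{2^{O(t)}}$.
For the lower bound, color the triples independently and uniformly.
The expected number of monochromatic $K_t$-s is $\binom{N}{t}2^{1-\binom{t}{3}}$,
and the following is immediate.

\begin{thm*}[Erd\H{o}s~\cite{erdos}, Erd\H{o}s, Hajnal and Rado~\cite{ehr}]
$\;r_3(t) \geq 2^{(1/6-o(1))t^2}$.
\end{thm*}

It was conjectured in~\cite{ehr} that the double exponential is the truth,
and Erd\H{o}s offered \$500 for a proof.
Additional colors lend some support to this belief.
With four colors, Erd\H{o}s and Hajnal obtained a double exponential lower bound (see~\cite{grs}),
and with three colors Conlon, Fox and Sudakov~\cite{cfs} obtained $2^{t^{\Omega(\log t)}}$.

Independent coloring of the triples has also been surpassed away from the diagonal.
It is shown in~\cite{cfs} that $r_3(s,t) \geq 2^{\Omega(st\log(t/s))}$
when $s \geq 4$ and $t/s$ is large,
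and Fox and He~\cite{fh} extended bounds of this kind to sparser red hypergraphs.
For graphs, exponential improvements over the random coloring are due to
Conlon and Ferber~\cite{cf} for three or more colors,
and to Ma, Shen and Xie~\cite{msx} and Brada\v{c}~\cite{bradac} off the diagonal.
Mulrenin and Pohoata~\cite{mp} have recently applied Brada\v{c}'s digraphs
to off-diagonal problems for triples.

None of this affects the diagonal case with two colors.
As far as we know, even the weakest form of the conjecture has been open:
is the random coloring suboptimal in the exponent?
That is, does $\log_2 r_3(t)$ exceed $(1/6+\varepsilon)t^2$ for some fixed $\varepsilon>0$?
We answer this question in the affirmative.

\begin{prop}\label{main}
For all sufficiently large $t$, $\;\;r_3(t) > 2^{0.18\,t^2}$.
\end{prop}

This improves the random bound by a factor of $2^{(1/75-o(1))t^2}$.
The exponent is still quadratic, and the conjecture of~\cite{ehr} itself remains open.

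We borrow the nested blow-up from the work of Even-Zohar and Linial~\cite{el} on $4$-vertex graphs.
Thomason~\cite{thomason} had used tensor products to construct graphs
with fewer monochromatic $4$-cliques than a random graph.
They improved on this by letting one factor of the product be a nested blow-up.
Our construction has a similar structure in the links of a hypergraph.
Each link comes from a tensor product, one factor of which is blown up along a partition into blocks,
and the blocks are filled with a smaller coloring of the same kind.

\emph{Overview:}
Section~\ref{constsect} assembles a random coloring
that contains no red $K_t$, for algebraic reasons.
In Section~\ref{compsect} we show that with high probability it contains no blue $K_t$ either,
which proves Proposition~\ref{main}.
Section~\ref{discsect} comments on the source of the gain and on the limits of the method.

\section{Construction}\label{constsect}

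All our point sets are linearly ordered.
The \emph{forward link} of a point $u$ is the graph on the points after $u$,
in which $v$ and $w$ are adjacent if $uvw$ is red.
A coloring is determined by its forward links, and we obtain these from digraphs.

The \emph{tensor product} $G \otimes H$ of two digraphs is taken in the sense of~\cite{thomason,el}.
Its vertex set is $V(G) \times V(H)$,
and $(g,h) \to (g',h')$ if exactly one of $g \to g'$ and $h \to h'$ holds.
Let $D_d$ be the digraph on $\F_2^d \times \F_2^d$ with arcs
$$ (x,y) \to (x',y') \;\;\;\;\; \Leftrightarrow \;\;\;\;\; \langle x+x',\,y' \rangle = 1 \;, $$
where $\langle \cdot,\cdot \rangle$ is the standard bilinear form.
Splitting the coordinates shows that
$$ D_{c+b} \;=\; D_c \otimes D_b \;, $$
so $D_d$ is a tensor power of the $4$-vertex digraph $D_1$.
It is a binary, affine version of the digraph of Brada\v{c}~\cite{bradac},
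and Lemmas~\ref{full} and~\ref{empty} below are essentially his.

A sequence $z_1,\dots,z_k$ of vertices of a digraph, possibly with repetitions,
is \emph{full} if $z_j \to z_l$ for all $j<l$,
and \emph{empty} if $z_j \to z_l$ for no $j<l$.

\begin{lem}\label{full}
A full sequence in $D_d$ has length at most $d+1$.
\end{lem}

\begin{proof}
Let $(x_1,y_1),\dots,(x_k,y_k)$ be full.
The functional $\langle \cdot,y_l \rangle$ takes the value $\langle x_l,y_l \rangle+1$
at $x_1,\dots,x_{l-1}$, and hence on their affine hull.
Thus $x_l$ lies outside this hull, and $x_1,\dots,x_k$ are affinely independent.
\end{proof}

The first building block is a device of Conlon, Fox and Sudakov~\cite{cfs},
who gave every point an independent random link, pulled back from a fixed graph with no large cliques.
For every pair of points $u<v$, choose a vertex $\alpha_u(v)$ of $D_a$, independently and uniformly.
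Color $u<v<w$ red if and only if $\alpha_u(v) \to \alpha_u(w)$.
We call this random coloring $T_a$.

By Lemma~\ref{full} there is no red $K_{a+3}$ in $T_a$.
With $a = t-3$, a union bound over the blue $K_t$-s recovers the constant $1/6$,
as follows from Corollary~\ref{inner}.
The advantage of $T_a$ is that $a$ can be lowered considerably
at a small price in the probability of a blue clique.
This leaves spare room in red, which we spend on a blow-up.

We now define the coloring of Proposition~\ref{main}. Set
$$ a = \lfloor t/3 \rfloor, \qquad b = \lfloor t/6 \rfloor, \qquad
c = \lfloor t/2 \rfloor - 4, \qquad n = b+c, $$
$$ \mu = 0.073, \qquad \varphi = 0.107, \qquad
M = \lceil 2^{\mu t^2} \rceil, \qquad F = \lceil 2^{\varphi t^2} \rceil . $$
Take $MF \geq 2^{0.18t^2}$ ordered points,
and cut them into $M$ consecutive \emph{blocks} of size $F$, numbered $1,\dots,M$.
The number of the block containing $v$ is denoted $\bar v$.
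Make the following random choices, independently of each other.
\begin{itemize}
\item For every pair $u<v$ within a block, a uniform vertex $\alpha_u(v)$ of $D_a$.
\item For every pair of blocks $i<j$, a uniform vector $x_{ij} \in \F_2^c$.
\item For every block $i$ and point $v$ with $i<\bar v$,
a uniform vector $y_{iv} \in \F_2^c$ and a uniform vertex $\beta_i(v)$ of $D_b$.
\end{itemize}
For $i < \bar v$, these determine a vertex of $D_c \otimes D_b = D_n$,
$$ \lambda_i(v) \;=\; \big( (x_{i\bar v},\,y_{iv}),\; \beta_i(v) \big) \;. $$
The triples are colored according to Table~\ref{ruletable}.

\begin{table}[ht]
\centering\renewcommand{\arraystretch}{1.6}
\begin{tabular}{c l l}
\hline\hline
Rule & Blocks of $u<v<w$ & The triple $uvw$ is red \\
\hline\hline
(A) & $\bar u < \bar v \leq \bar w$ & if and only if $\lambda_{\bar u}(v) \to \lambda_{\bar u}(w)$ \\
\hline
(B) & $\bar u = \bar v < \bar w$ & always \\
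\hline
(C) & $\bar u = \bar v = \bar w$ & if and only if $\alpha_u(v) \to \alpha_u(w)$ \\
\hline\hline
\end{tabular}
\caption{The coloring}
\label{ruletable}
\end{table}

Rule (A) is a partial blow-up.
It sees the first point of a triple only through its block,
and so does the factor $D_c$ for the middle point.
Rule (C) nests a copy of $T_a$ in each block.
Rule (B), which exploits the order in the manner of the stepping-up lemma,
stops blue cliques from taking advantage of the blow-up.

\begin{lem}\label{shape}
For every outcome of the random choices, there is no red $K_t$.
Moreover, a blue clique has exactly one point in each block that it meets, except possibly the last.
\end{lem}

\begin{proof}
Let $u$ be the first point of a red clique.
Its other points in the block $\bar u$ are mapped by $\alpha_u$ to a full sequence in $D_a$.
Its points in later blocks are mapped by $\lambda_{\bar u}$ to a full sequence in $D_n$.
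By Lemma~\ref{full}, the clique has at most $1+(a+1)+(n+1) \leq t-1$ points.
The second claim follows from rule (B).
\end{proof}

\section{Computation}\label{compsect}

It remains to exclude the blue $K_t$-s.
We first estimate the probability of an empty sequence in a single link,
and then take a union bound.
Throughout, $z_+ = \max(z,0)$, and the constants in $O(\cdot)$ are absolute.

Let $P_d(k)$ be the probability that $k$ independent uniform vertices $(x_l,y_l)$ of $D_d$
form an empty sequence.
Denote by $d_l$ the dimension of the affine hull of $x_1,\dots,x_l$.
The sequence is empty if and only if for every $l$
the functional $\langle \cdot,y_l \rangle$ is constant on this hull.
Therefore
\begin{equation}
P_d(k) \;=\; \E\; 2^{-(d_1+\dots+d_k)} \;.
\label{dims}
\end{equation}
An index $l \geq 2$ is called \emph{idle} if $d_l = d_{l-1}$. Define
$$ g_d(k) \;=\; \int_0^k \min(z,d)\,dz \;=\; \frac{k^2-(k-d)_+^2}{2} \;, \qquad
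G_d(k) \;=\; \int_0^k g_d(z)\,dz \;=\; \frac{k^3-(k-d)_+^3}{6} \;. $$

\begin{lem}\label{empty}
For all $d \geq 0$ and $k \geq 1$, $\;\;P_d(k) \leq 2^{2k-g_d(k)}$.
\end{lem}

\begin{proof}
Split the expectation in~(\ref{dims}) according to the set of idle indexes.
Given $x_1,\dots,x_{l-1}$, the index $l$ is idle with probability $2^{d_{l-1}-d}$.
Together with its term $2^{-d_l}$, an idle index thus contributes a factor of $2^{-d}$.
The $j$th non-idle index among $2,\dots,k$ contributes at most $2^{-j}$.
The product of these factors is at most $2^{-S}$, where
$$ S \;=\; \sum_{j=1}^{k-1} \min(j,d) \;\geq\; g_d(k)-k \;. $$
There are fewer than $2^k$ possible sets of idle indexes.
\end{proof}

The forward links of $T_a$ are independent,
so a given $k$-set is blue with probability $\prod_{j=1}^{k-1}P_a(j)$. This yields,

\begin{cor}\label{inner}
In $T_a$, a given set of $k \leq t$ points is a blue clique
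with probability at most $2^{-G_a(k)+O(t^2)}$.
\end{cor}

The next lemma extends Lemma~\ref{empty} to the product $D_c \otimes D_b$, as it is used in rule (A).
It describes $m$ points in distinct blocks, followed by $k$ points in one further block.
The $y$-coordinates of the first $q$ points are ignored.

\begin{lem}\label{product}
Let $0 \leq q \leq m$ and $k \geq 1$, where $m+k \leq t$.
Let $X_1,\dots,X_{m+k}$ be random vectors in $\F_2^n = \F_2^c \times \F_2^b$.
Suppose that the last $k$ of them share their first component,
and that apart from this all components are independent and uniform.
Let $Y_{q+1},\dots,Y_{m+k}$ be uniform in $\F_2^n$, independently of each other and of the $X_l$.
Then the probability that
\begin{equation}
\langle X_j+X_l,\,Y_l \rangle = 0 \;\;\;\;\; \text{for all $j<l$ with $l>q$}
\label{system}
\end{equation}
is at most $2^{-\Lambda+O(t)}$, where
$$ \Lambda \;=\; \frac{m^2-q^2}{2} \;+\; mk \;+\; \Gamma \;-\; \frac{(m+k-n)_+^2-(k-n)_+^2}{2} \;,
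\qquad
\Gamma = \begin{cases} bk-b^2/2 & k \geq b, \\ 0 & k<b. \end{cases} $$
\end{lem}

\begin{proof}
Define $d_l$ and the idle indexes as above, for the sequence $X_1,\dots,X_{m+k}$.
As in~(\ref{dims}), the probability in question is $\E\,2^{-\sum_{l>q}d_l}$.
Put $\tau = m+k-n$, and note that
\begin{equation}
\max_{0 \leq z \leq m} \left( \tau z - \frac{z^2}{2} \right)
\;=\; \frac{(m+k-n)_+^2-(k-n)_+^2}{2} \;.
\label{maxz}
\end{equation}

We expose the vectors in two rounds, starting with $X_1,\dots,X_{m+1}$,
which are independent and uniform in $\F_2^n$.
Let $l_1<\dots<l_i$ be the idle indexes up to $m+1$.
Let $W$ be the span of $X_2+X_1,\dots,X_{m+1}+X_1$, so that $\dim W = m-i$.
Let $Z = \{0\} \times \F_2^b$ and $e = \dim (W \cap Z)$.
Observe that $i+e \leq m$.

In the second round, the differences $X_l+X_{m+1}$ for $l>m+1$ are independent and uniform in $Z$.
Their images modulo $W$ are uniform in a space of dimension $b-e$.
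Hence, by~(\ref{dims}),
\begin{equation}
\E\left[\, 2^{-\sum_{l>m}d_l} \;\middle|\; X_1,\dots,X_{m+1} \right]
\;=\; 2^{-k(m-i)} \, P_{b-e}(k) \;.
\label{second}
\end{equation}

We return to the first round.
With no idle indexes, $d_l$ would equal $l-1$.
The idle index $l_j$ lowers $d_l$ by one for every $l \geq l_j$, and so
$$ \sum_{q<l\leq m} d_l \;+\; k(m-i) \;\geq\;
\frac{m^2-q^2}{2} + mk - \sum_{j=1}^{i}(m+k-l_j+1) - O(t) \;. $$
On the other hand, the hull has dimension $l_j-1-j$ when $X_{l_j}$ falls in it.
Thus a given set $\{l_1,\dots,l_i\}$ occurs with probability at most $\prod_j 2^{\,l_j-1-j-n}$.
The two exponents attached to $l_j$ add up to $\tau-j$,
and $\sum_{j=1}^i(\tau-j) \leq \tau i - i^2/2$.
By~(\ref{second}), this set of idle indexes contributes to the expectation at most
\begin{equation}
2^{\,-(m^2-q^2)/2 \,-\, mk \,+\, \tau i \,-\, i^2/2 \,+\, O(t)} \;\cdot\;
\E\left[\, P_{b-e}(k) \;\middle|\; l_1,\dots,l_i \,\right] \;.
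\label{contribution}
\end{equation}
There are $2^m$ such sets.
If $k<b$, we bound the last factor by $1$, and the lemma follows from~(\ref{maxz}).

Suppose that $k \geq b$.
Invertible linear maps of $\F_2^n$ preserve both the distribution of the first round and its idle indexes.
Given these indexes, $W$ is therefore a uniform subspace of dimension $m-i$.
It contains a fixed subspace of dimension $e$ with probability at most $2^{-e(n-m+i)}$,
and $Z$ has at most $4 \cdot 2^{e(b-e)}$ subspaces of this dimension.
Furthermore,
$$ g_{b-e}(k) \;=\; (b-e)k - \frac{(b-e)^2}{2} \;=\; \Gamma - ek + eb - \frac{e^2}{2} \;. $$
By Lemma~\ref{empty}, each possible value of $e$ contributes
to the last factor of~(\ref{contribution}) at most
$$ 2^{\,e(b-e) \,-\, e(n-m+i) \,-\, g_{b-e}(k) \,+\, O(t)}
\;=\; 2^{\,-\Gamma \,+\, e(\tau-i) \,-\, e^2/2 \,+\, O(t)} \;. $$
Finally,
$$ \tau i - \frac{i^2}{2} + e(\tau-i) - \frac{e^2}{2} \;=\; \tau(i+e) - \frac{(i+e)^2}{2} \;, $$
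which is bounded by~(\ref{maxz}) since $i+e \leq m$.
Summing over $e$ and over the sets of idle indexes completes the proof.
\end{proof}

We can now set up the union bound.
Let $v_1<\dots<v_t$ be a blue $K_t$.
By Lemma~\ref{shape}, for some $0 \leq s<t$ the points $v_1,\dots,v_s$ lie in distinct blocks $i_1<\dots<i_s$,
and the remaining $k = t-s$ points lie in one later block $i_{s+1}$.
Let $p = \min(s,\lfloor t/3 \rfloor)$.
We forget the first $p$ points and remember only their blocks.
What remains,
$$ \omega \;=\; (i_1,\dots,i_{s+1};\; v_{p+1},\dots,v_t) \;, $$
is called the \emph{trace} of the clique.
For each $s$ there are at most $M^{s+1}F^{t-p}$ possible traces.

Fix a possible trace $\omega$.
Let $E_0$ be the event that $v_{s+1},\dots,v_t$ form a blue clique.
For $1 \leq h \leq s$ we define an event $E_h$ as follows.
For $l > \max(h,p)$, write $\lambda_{i_h}(v_l) = (X_l,Y_l) \in \F_2^n \times \F_2^n$.
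For $h<j \leq p$, let $X_j = (x_{i_h i_j},\xi_j)$, with an unspecified $\xi_j \in \F_2^b$.
Then $E_h$ is the event that, for \emph{some} choice of the vectors $\xi_j$,
$$ \langle X_j+X_l,\,Y_l \rangle = 0 \;\;\;\;\; \text{for all $h<j<l \leq t$ with $l>p$.} $$

If a blue $K_t$ has trace $\omega$, then all of $E_0,\dots,E_s$ occur.
Indeed, the triples $v_hv_jv_l$ are colored by rule (A),
and we may take $\xi_j$ to be the $x$-coordinate of $\beta_{i_h}(v_j)$.
These events are independent.
The event $E_0$ depends only on the maps $\alpha_u$,
and $E_h$ only on the choices that define $\lambda_{i_h}$.

To estimate $\Pr(E_h)$, let $m = s-h$ and $q = (p-h)_+$.
This probability is at most the expected number of successful choices of the $\xi_j$.
That number is $2^{bq}$ times the probability of success when the $\xi_j$ are independent and uniform,
which, after shifting the indexes by $h$, is exactly the probability of~(\ref{system}).
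By Lemma~\ref{product},
\begin{equation}
\Pr(E_h) \;\leq\; 2^{\,bq-\Lambda+O(t)} \;.
\label{Eh}
\end{equation}

It is convenient to rescale by $t$.
Put $\sigma = s/t$, $\kappa = 1-\sigma$ and $\rho = \min(\sigma,1/3)$, and let
$$ \gamma(\kappa) = \begin{cases} \kappa/6-1/72 & \kappa \geq 1/6, \\ 0 & \kappa<1/6, \end{cases}
\qquad\qquad
\delta(\sigma) = \begin{cases} \sigma^2/6-\sigma^3/3 & \sigma \leq 1/3, \\ 1/162 & \sigma \geq 1/3. \end{cases} $$
Then $\Gamma \geq \gamma(\kappa)t^2-O(t)$, while $\delta$ is the integral of the last term of $\Lambda$:
$$ \delta(\sigma) \;=\; \int_0^\sigma \frac{(z+\kappa-2/3)_+^2-(\kappa-2/3)_+^2}{2}\,dz \;. $$
Multiply the bounds~(\ref{Eh}) for $h=1,\dots,s$,
the bound on $\Pr(E_0)$ from Corollary~\ref{inner}, and the number of traces.
Replacing sums by integrals, and $a,b,n,p$ by $t/3,\,t/6,\,2t/3,\,\rho t$,
changes the exponent by $O(t^2)$.
We conclude that a blue $K_t$ with a given $s$ exists with probability at most
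$2^{-\Psi(\sigma)t^3+O(t^2)}$, where
\begin{equation}
\Psi(\sigma) \;=\; \frac{\sigma^3-\rho^3}{6} + \frac{\kappa\sigma^2}{2} + \sigma\gamma(\kappa)
- \delta(\sigma) - \frac{\rho^2}{12} + G_{1/3}(\kappa) - \mu\sigma - \varphi(1-\rho) \;.
\label{psi}
\end{equation}

For $\sigma \leq 2/3$ we have $\sigma\gamma(\kappa)+G_{1/3}(\kappa) = 19/162-\sigma/8$,
and for $\sigma \geq 2/3$ we have $G_{1/3}(\kappa) = \kappa^3/6$.
Substitution in~(\ref{psi}) gives the following.
\begin{center}
\renewcommand{\arraystretch}{1.8}
\begin{tabular}{l l}
\hline
Range & $\Psi(\sigma)$ \\
\hline
$0 \leq \sigma \leq \frac13$ &
$\frac{19}{162}-\varphi-\left(\frac18+\mu-\varphi\right)\sigma+\frac14\sigma^2-\frac16\sigma^3$ \\
$\frac13 \leq \sigma \leq \frac23$ &
$\frac{31}{324}-\frac23\varphi-\left(\frac18+\mu\right)\sigma+\frac12\sigma^2-\frac13\sigma^3$ \\
$\frac23 \leq \sigma \leq 1$ &
$\frac{47}{324}-\mu-\frac23\varphi+\mu\kappa-\sigma\left(\frac12\kappa^2-\gamma(\kappa)\right)$ \\
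\hline
\end{tabular}
\end{center}

\begin{lem}\label{positive}
For $\mu = 0.073$ and $\varphi = 0.107$, we have $\Psi(\sigma)>0.0004$ for all $\sigma \in [0,1]$.
\end{lem}

\begin{proof}
In the first range $\Psi''(\sigma) = 1/2-\sigma>0$, so $\Psi$ lies above its tangent at $0.24$.
Since $\Psi(0.24)>0.00053$ and $\Psi'(0.24) = 0.0002$,
this tangent exceeds $0.0004$ for all $\sigma \geq 0$.

In the second range $\Psi'(\sigma) = \sigma(1-\sigma)-0.198 \geq 2/9-0.198>0$.
Hence $\Psi(\sigma) \geq \Psi(1/3)$, which has already been bounded.

In the third range $\kappa \leq 1/3$.
If $\kappa<1/6$, then $\sigma\kappa^2/2 \leq 5\kappa/72$.
If $\kappa \geq 1/6$, then $\kappa^2/2-\gamma(\kappa) = (\kappa-1/6)^2/2 \leq \kappa/24$.
As $\mu>5/72$, in both cases
$$ \Psi(\sigma) \;\geq\; \frac{47}{324}-\mu-\frac{2\varphi}{3} \;>\; 0.0007 \;. $$
This covers the whole interval.
\end{proof}

Summing over $s$, the probability that the coloring has a blue $K_t$
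is at most $t \cdot 2^{-0.0004t^3+O(t^2)}$, which tends to zero.
By Lemma~\ref{shape} it never has a red $K_t$.
Since there are at least $2^{0.18t^2}$ points, Proposition~\ref{main} follows.

\begin{rmk*}
The gain is easiest to see for a clique that meets $t$ different blocks.
In units of $t^3$, the random coloring has exponent $1/6$.
We lose $1/162$ by lowering the dimension of the links from $t$ to $2t/3$.
Forgetting the first $t/3$ points loses another $1/162$ for the triples among them,
and $1/108$ for the vectors $\xi_j$.
In return it saves $\varphi/3 \approx 0.0357$ in the union bound,
against a total loss of $7/324 \approx 0.0216$.
\end{rmk*}

\section{Discussion}\label{discsect}

The constructions of~\cite{thomason,el} make monochromatic cliques less frequent than at random.
For blue cliques, ours does not.
Since $d_l \leq l-1$ in~(\ref{dims}),
a set of $t$ points in distinct blocks is blue with probability at least $2^{-\binom{t}{3}}$.
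The expected number of blue $K_t$-s is therefore $2^{\Omega(t^3)}$,
although with high probability there are none.
The blow-up makes a vast number of potential cliques depend on the same trace,
and it is the traces that are unlikely to appear.

The constant $0.18$ has no special significance.
The proportions of $a$, $b$ and $c$ were chosen so that Lemma~\ref{positive} can be checked by hand.
One could nest more levels of blocks, or split $D_n$ into more factors,
and we do not know what the best constant of this kind is.

However, such variations will not change the order of the exponent.
Points with the same $x$-coordinate are never adjacent in a link,
so every forward link in our coloring has chromatic number at most $2^a+2^n \leq 2^t$.
In any coloring with this property, one can repeatedly pick the first point
and pass to a largest independent set of its link.
On $2^{t^2}$ points this process produces a blue $K_t$.
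To show that $\log r_3(t)/t^2 \to \infty$, one would need links of a different nature.

What about other uniformities?
The stepping-up lemma (see~\cite{grs}) states that for $k \geq 3$,
if $r_k(t)>N$ then $r_{k+1}(2t+k-4)>2^N$.
Hence the improvement is inherited by all the bounds derived from it.
For example, for large $t$,
$$ r_4(2t-1) \;>\; 2^{2^{0.18t^2}} \;. $$
For graphs, on the other hand, we see no analogue of the argument.
Here a single link suffices to exclude red cliques, which leaves us free to identify the links of many points.
In a graph, the same edges would have to serve both purposes.
Whether $r_2(t) \geq (\sqrt2+\varepsilon)^t$ for some $\varepsilon>0$ remains open.

\begin{thebibliography}{99}

\bibitem{bradac}
D.~Brada\v{c}.
Off-diagonal Ramsey numbers.
arXiv:2605.28793, 2026.

\bibitem{cf}
D.~Conlon and A.~Ferber.
Lower bounds for multicolor Ramsey numbers.
\emph{Adv. Math.}, 378:107528, 2021.

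\bibitem{cfs}
D.~Conlon, J.~Fox, and B.~Sudakov.
Hypergraph Ramsey numbers.
\emph{J. Amer. Math. Soc.}, 23:247--266, 2010.

\bibitem{erdos}
P.~Erd\H{o}s.
Some remarks on the theory of graphs.
\emph{Bull. Amer. Math. Soc.}, 53:292--294, 1947.

\bibitem{ehr}
P.~Erd\H{o}s, A.~Hajnal, and R.~Rado.
Partition relations for cardinal numbers.
\emph{Acta Math. Acad. Sci. Hungar.}, 16:93--196, 1965.

\bibitem{er}
P.~Erd\H{o}s and R.~Rado.
Combinatorial theorems on classifications of subsets of a given set.
\emph{Proc. London Math. Soc. (3)}, 2:417--439, 1952.

\bibitem{el}
C.~Even-Zohar and N.~Linial.
A note on the inducibility of $4$-vertex graphs.
\emph{Graphs Combin.}, 31:1367--1380, 2015.

\bibitem{fh}
J.~Fox and X.~He.
Independent sets in hypergraphs with a forbidden link.
\emph{Proc. London Math. Soc.}, 123:384--409, 2021.

\bibitem{grs}
R.~L. Graham, B.~L. Rothschild, and J.~H. Spencer.
\emph{Ramsey Theory}. Wiley, second edition, 1990.

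\bibitem{msx}
J.~Ma, W.~Shen, and S.~Xie.
An exponential improvement for Ramsey lower bounds.
arXiv:2507.12926, 2025.

\bibitem{ms}
D.~Mubayi and A.~Suk.
A survey of hypergraph Ramsey problems.
In \emph{Discrete Mathematics and Applications}, pages 405--428. Springer, 2020.

\bibitem{mp}
E.~Mulrenin and C.~Pohoata.
On some off-diagonal hypergraph Ramsey problems.
arXiv:2611.32594, 2026.

\bibitem{thomason}
A.~Thomason.
Graph products and monochromatic multiplicities.
\emph{Combinatorica}, 17:125--134, 1997.

\end{thebibliography}

\end{document}
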